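\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\fpr}{fpr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Sing}{Sing}

\title{Monodromy of branched covers of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which Galois groups can occur for enumerative problems with a fixed number of parameters. We prove a Guralnick--Thompson theorem in every dimension: for an indecomposable finite cover $X\to\PP^n$ with $X$ smooth or log canonical, the canonical volume of $X$ grows linearly with the degree, unless the monodromy group has alternating socle or is affine with bounded point stabilizer. In particular, such a cover of large degree and bounded volume is solvable in radicals only if it becomes abelian after solving one equation of bounded degree. The main step is a lower bound for the ramification divisor that holds for arbitrary singularities. It is proved by applying the Hodge index theorem to cotangent classes on moduli of pointed curves.
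\end{abstract}

\maketitle

\section{Introduction}

An enumerative problem with $n$ parameters gives rise to a branched cover $X\to\PP^n$, whose fibres are the solution sets. The \textit{Galois groups} of such problems go back to Jordan \cite{Jor}. Harris identified them with monodromy groups and computed many classical examples \cite{Har}. The pattern that emerged is that the group is fully symmetric unless some special geometry intervenes, as it does for the $27$ lines on a cubic surface and the $28$ bitangents of a plane quartic.

Symmetry is one source of such geometry. Brazelton and Raman showed that the lines on an $S_4$-symmetric cubic surface, a problem with parameter space $\PP^2$, have the Klein $4$-group as Galois group and can be written in radicals \cite{BR}. Other symmetry groups are treated in \cite{PT,BLR}. These computations raise a general question. \textit{With a fixed number of parameters, which groups other than symmetric groups can occur, and which problems are solvable in radicals?} Every cover factors into indecomposable ones, so the basic case is that of a primitive group.

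For one parameter the question goes back to Ritt \cite{Rit}. Guralnick and Thompson conjectured that, for covers of $\PP^1$ of bounded genus, only finitely many composition factors occur besides cyclic and alternating groups \cite{GT}. The proof was completed by Frohardt and Magaard \cite{FM2}, after work of many authors including \cite{LS,LSh}. Neftin and Zieve have since classified the indecomposable covers of large degree and bounded genus \cite{NZ}.

In this paper we prove \textit{a theorem of this kind in every dimension}, with the canonical volume in place of the genus. Restricting to a line in $\PP^n$ only controls the number $K_X\cdot L^{n-1}$, where $L$ is the pullback of a hyperplane, and this number can be large even for a rational surface. The classical positivity theorems for smooth covers of $\PP^n$ \cite{Laz1,Ein} show that $K_X+(n+1)L$ is ample, but do not make $K_X$ positive. The hardest groups are those like $\mathrm{Sp}_{2g}(\FF_2)$ acting on theta characteristics, where only about half of the sheets ramify over each branch component.

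\subsection{Main results}
We work over $\CC$. A normal variety $X$ is of \textit{lc type} if $(X,\Theta)$ is log canonical for some $\Theta\ge0$; smooth varieties are examples. A primitive group is of \textit{alternating type} if its socle is $A_m^t$ with $m\geq5$.

\begin{theorem}\label{main}
For every $n$ there is a constant $C$ with the following property. Let $f\colon X\to\PP^n$ be a finite surjective morphism with $X$ of lc type and with primitive monodromy group $G$. Then at least one of the following holds:
\begin{enumerate}
\item[(a)] $K_X-\frac1CL$ is big, and so $\vol(K_X)\ge C^{-n}\deg f$;
\item[(b)] $\deg f\le C$;
\item[(c)] $G$ is of alternating type;
\item[(d)] $G=\FF_p^k\rtimes G_0$ with $|G_0|\le C$, and the Galois closure $Z\to\PP^n$ has $-K_Z$ nef.
\end{enumerate}
\end{theorem}

Generic projections fall under (c). For $n=1$, case (d) says that the Galois closure has genus at most one, as for the power, Chebyshev and Latt\`es maps. Since $G_0$ acts irreducibly we have $k\le|G_0|$, and we obtain the following.

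\begin{corollary}
Fix $n$ and $v$, and consider indecomposable finite covers $X\to\PP^n$ with $X$ of lc type and $\vol(K_X)\le v$. Apart from cyclic and alternating groups, only finitely many simple groups occur in the socles of their monodromy groups. If such a cover is solvable in radicals, then it is solved by one equation of bounded degree followed by a bounded number of $p$-th roots, for a single prime $p$.
\end{corollary}

This applies to all indecomposable finite maps from any one smooth variety to $\PP^n$. Our second theorem needs no hypothesis on singularities, and so applies to arbitrary incidence varieties.

\begin{theorem}\label{large}
For every $n$ there is a constant $C$ with the following property. Let $X$ be smooth and projective, and let $f\colon X\to\PP^n$ be generically finite of degree greater than $C$, with primitive monodromy group not of alternating type. If the reduced branch divisor has degree $d$ and maximal multiplicity $m$, then
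\[
K_X-\Big(\frac{d}{Cm}-n-2\Big)L
\]
is pseudo-effective. In particular $X$ is of general type once $d>C(n+2)m$.
\end{theorem}

Thus an indecomposable problem with many solutions, a rational incidence variety, and a discriminant whose degree is large compared with its multiplicities must be of alternating type.

The constants are ineffective. Both theorems use the classification of finite simple groups through known bounds on fixed point ratios. Theorem \ref{main}, but not Theorem \ref{large}, also uses a theorem from a recent preprint of Fu and Song \cite{FS}.

\subsection{Paper structure}
In Section \ref{sec:groups} we collect the group theory. In Section \ref{sec:moduli} we attach a nef divisor to each sheet of a cover. In Section \ref{sec:ineq} we bound the ramification divisor from below and deduce Theorem \ref{large}, assuming a comparison between sheets that is proved in Section \ref{sec:sheets}. In Section \ref{sec:bounded} we treat branch divisors of bounded degree and prove Theorem \ref{main}.

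\subsection{Notation}
We argue with sequences of covers indexed by $i$, suppress the index, and pass to subsequences freely. The word \textit{bounded} and the symbol $o(1)$ refer to $i\to\infty$. We write $u\le u'$ if $u'-u$ is effective, for suitable representatives when classes appear. A curve class is \textit{movable} if it is nonnegative on effective divisors. Such classes pull back under generically finite morphisms, and we divide the pullback by the degree. We use \textit{Siu's inequality} \cite[Theorem 2.2.15]{Laz2}: if $u,u'$ are nef and $u^n>n\,u^{n-1}u'$, then $u-u'$ is big.

\section{Reviewing fixed point ratios}\label{sec:groups}

For a permutation $g$ of a finite set $\Omega$, let $\fpr(g)$ be the proportion of points that it fixes. In this section we isolate the three properties of monodromy groups that we need. See \cite{Bur} for a survey of the results quoted.

\begin{definition}
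A sequence of transitive groups $G\le\mathrm{Sym}(\Omega)$ with $|\Omega|\to\infty$ is \textit{admissible} if:
\begin{enumerate}
\item[(A1)] $\fpr(g)\le 2/3$ for all $g\neq1$;
\item[(A2)] for each fixed $k$, the subgroups generated by at most $k$ elements with $\fpr\ge1/k$ have bounded order;
\item[(A3)] either $\max_{g\ne1}\fpr(g)\to0$, or the sequence is \textit{quasirandom}: the least dimension of a nontrivial irreducible constituent of $\CC[\Omega]$ tends to infinity.
\end{enumerate}
\end{definition}

\begin{proposition}\label{admissible}
A sequence of primitive groups of unbounded degree, none of alternating type, has an admissible subsequence.
\end{proposition}

\begin{proof}
Property (A1) holds with the bound $4/7$ by \cite[Corollary 1]{GM}.

For (A3), note that a nontrivial constituent is faithful, since nontrivial normal subgroups are transitive. If one has bounded dimension, Jordan's theorem gives a nontrivial abelian normal subgroup of bounded rank. Then $G$ is affine over $\FF_p$ with $p\to\infty$, and $\fpr(g)\le1/p$ for $g\ne1$.

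For (A2), call $g$ small if $\fpr(g)\ge1/k$. Suppose $G$ is affine on $V$. A nontrivial small element forces the field to be bounded, and it fixes an affine subspace of bounded codimension. Given $k$ small elements, there are therefore subspaces $U$ of bounded dimension and $U'$ of bounded codimension such that, for every $h$ in the group they generate, $x\mapsto h(x)-x$ is an affine map $V/U'\to U$. There are boundedly many such maps.

Suppose $G$ is almost simple. By \cite[Theorem 1]{LS}, \cite[Theorem ($*$)]{LSh} and \cite{FM1}, nontrivial small elements exist for large $i$ only if $G$ is classical over a bounded field, and they are then linear with an eigenspace of bounded codimension. After scaling, the preceding argument applies.

Suppose $G$ is of simple diagonal type with socle $T^l$. A small element is conjugate to some $(\varphi,\sigma)\in\mathrm{Aut}(T)\times S_l$, which fixes the coset of $(x_1,\dots,x_l)$ exactly when $x_sx_t^{-1}=\varphi(x_{\sigma s}x_{\sigma t}^{-1})$ for all $s,t$. If $|T|$ is bounded, smallness forces $\varphi=1$ and $\sigma$ to move boundedly many indices. Small elements then centralize all but boundedly many factors of the socle, which gives (A2). If $|T|\to\infty$, there are no nontrivial small elements, as we check in three cases.
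\begin{itemize}
\item For $\sigma=1$ the fixed point ratio is at most $|C_T(\varphi)|/|T|$.
\item For $\sigma\ne1$ and $l\ge3$, take $s\ne\sigma s$ and $t\notin\{s,\sigma s\}$. The equation determines $x_{\sigma s}$, so the ratio is at most $1/|T|$.
\item For $\sigma\neq1$ and $l=2$ it is the proportion of $T$ inverted by $\varphi$. This tends to $0$, because either $C_T(\varphi^2)$ is proper or we are counting involutions in $T\langle\varphi\rangle$.
\end{itemize}

By the O'Nan--Scott theorem, any remaining group lies in $G_1\wr S_s$ in product action on $\Omega_1^s$, with $G_1$ of one of the last two kinds. A small element affects boundedly many coordinates, which suffices if $|\Omega_1|$ is bounded. Otherwise it lies in $G_1^s$ and its coordinates are small, so we reduce to $G_1$.
\end{proof}

\begin{remark}\label{subgroups}
In a quasirandom admissible sequence, subgroups whose index grows slowly enough again form an admissible sequence. Indeed, restriction to a subgroup of index $I$ divides the dimensions of constituents by at most $I$, which also gives transitivity.
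\end{remark}

\section{Moduli constructions}\label{sec:moduli}

In this section we view a cover as a family of covers of $\PP^1$, and describe the divisors along which branch values approach a moving point. We refer to \cite{ACG} for stable curves, admissible covers, and the nefness of the cotangent classes $\psi$ and of the relative log dualizing sheaf.

\subsection{Clusters}
Let $X$ be smooth and projective of dimension $n$, and let $(y,b)\colon X\to\PP^1\times B$ be generically finite and surjective, with monodromy group $G\le\mathrm{Sym}(\Omega)$. A prime divisor is \textit{horizontal} if it dominates $B$, and \textit{vertical} otherwise. Put $M=y^*\mathcal O(1)$. Let $R$ be the horizontal part of the ramification divisor, and let $D$ be the horizontal part of the pullback of the reduced branch divisor. Let $(y_r)_{r\in I}$ be the branch values of $y$ over the geometric generic point of $B$, together with $0,1,\infty$.

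Let $W$ be a smooth projective equivariant model of a Galois extension of $\CC(\PP^1\times B)$ that contains $\CC(X)$ and the $y_r$. Each $v\in\Omega$ gives a map $W\to X$, and we use a fixed one to pull back classes. We enlarge the extension and blow up $W$ finitely many times without comment. In particular, the divisors below have simple normal crossing support, and those we compare are locally totally ordered, so that their maxima and minima are Cartier. We often use the following principle:
\begin{equation}\label{compare}
\text{if $u-u'$ is effective near a curve $\Gamma$ and does not contain it, then }u\cdot\Gamma\ge u'\cdot\Gamma.
\end{equation}
For instance, a maximum of nef divisors is nef.

Let $H_r$ and $H_{rr'}$ be the pullbacks of the diagonal of $\PP^1\times\PP^1$ under $(y,y_r)$ and $(y_r,y_{r'})$. For a nonempty proper subset $c\subset I$, put
\[
\delta_c=\max\Big(0,\ \min_{r\in c}H_r-\max_{r\notin c}H_r\Big).
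\]
We call $c$ a \textit{cluster} at the points $w$ of the support of $\delta_c$. Near such a point, the $y_r$ with $r\in c$ lie in a small disc around $y$, separated from the other $y_r$ by an annulus whose modulus tends to infinity. The clusters at $w$ are nested. The divisors
\[
N=\max_rH_r=\sum_c\delta_c,\qquad H^{(l)}=\max_{|c|\le l}\sum_{r\in c}H_r=\sum_c\min(l,|c|)\,\delta_c
\]
are nef, and
\begin{equation}\label{second}
\delta^{(l)}:=\sum_{|c|=l}\delta_c=2H^{(l)}-H^{(l-1)}-H^{(l+1)}.
\end{equation}
We call $X$ \textit{prepared} if the Galois-invariant divisors of this section, and those attached to the fixed sheet, descend to $X$. This is achieved by blowing up. Let $N'$ be the vertical part of $N$ on $X$, so that $N\le D+N'+3M$.

\begin{lemma}\label{field}
Let $V$ be a prime divisor of $X$. Put $\xi=\partial/\partial y$ if $\ord_Vy\ge0$, and $\xi=\partial/\partial(1/y)$ otherwise. If $k\geq 0$ and $\ord_V(\xi\phi)\ge\ord_V\phi-k$ for all rational functions $\phi$, then $V$ has multiplicity at most $k$ in $N$.
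\end{lemma}

\begin{proof}
We may assume $\ord_Vy\ge0$. Let $\Phi=\prod(y-y_r)$, the product being over the finite $y_r$. Then
\[
\prod\big(1+t/(y-y_r)\big)=\sum_j t^j\,\xi^j\Phi/(j!\,\Phi).
\]
The $j$-th coefficient has order at least $-jk$, so the Newton polygon gives $\ord_V(y-y_r)\le k$.
\end{proof}

\subsection{A nef divisor for each sheet}
The line marked by $y$ and the $y_r$ extends to a family of stable rational curves over $W$. We root each dual tree at the \textit{top} component, the one separating $0,1,\infty$. The direction away from the top is \textit{inward}. The \textit{length} of a node with local equation $zz'=t$ is the local divisor $\operatorname{div}(t)$ on $W$. The \textit{level} of a component is the sum of the lengths between it and the top. Thus $H_{rr'}$ is the level at which $y_r$ and $y_{r'}$ separate, and clusters correspond to the nodes between $y$ and the top.

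The fibres of $X\to B$ extend to admissible covers of these curves. A sheet $v$ gives a point $x$ over $y$. Take the connected component of $x$, mark on it only $x$, the ramification points and the points over $0,1,\infty$, and stabilize. This gives a family $\mathcal C_v$ of stable curves, with node lengths $\ell_e$. By adjoining the marked points and a level structure, we arrange that monodromy along subvarieties of $W$ does not permute the branches of the nodes.

Each node of $\mathcal C_v$ comes from a chain in the admissible cover. The outward side of every node of the cover contains marked points, and a component with two outward nodes has a third special point, by Riemann--Hurwitz. So the chain runs monotonically in the target tree and has constant degree $d_e$, which we call the \textit{index} of $e$. Across $e$ the level changes by $\pm d_e\ell_e$.

For a cluster $c$, let $G_c\le G$ be the monodromy group of its disc. We call $c$ \textit{active} for $v$ if the component over the disc that contains $x$ has another marked point. Both notions are locally constant on the support of $\delta_c$. Define
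\[
a_v=\sum_{c\text{ active for }v}\delta_c\le N.
\]
The point $x$ lies on the stable component over the smallest active cluster, or over the top if there is none. That component has level $a_v$. So $dy$, as a section of $\psi_x+2M$, has divisor $a_v$, and
\begin{equation}\label{psi}
a_v\equiv\psi_x+2M.
\end{equation}
In particular $a_v$ is nef. For the fixed sheet we have $a_v\le2R+N'+3M$. If (A1) holds, then the average $\bar a$ of the $a_v$ satisfies $\bar a\ge D/3$.

\subsection{Sparse sets of sheets}

\begin{lemma}\label{sparse}
Fix $l\ge1$ and $\epsilon>0$. Let $\beta\le D$ consist of the components whose ramification index divides $l$ and which lie over a branch value whose inertia generator $g$ has $\fpr(g^l)\le\epsilon$. Then $\beta\cdot\gamma\le4(n\epsilon)^{1/n}N\cdot\gamma$ for every movable $\gamma$.
\end{lemma}

\begin{proof}
Let $\beta_v$ be the union of the connected components of $\delta^{(1)}$ on which the generator $g$ of $G_c$ satisfies $\fpr(g^l)\le\epsilon$ and $g^lv=v$. Then $\beta\le\beta_v$ for the fixed sheet.

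Let $P=2N+A$, where $A$ is the pullback of a small ample class on $B$. Then $P$ is nef and big, and $P-\delta^{(1)}$ is nef by \eqref{second}. For $t>0$ put $Q=P+t(P-\delta^{(1)})$. For $0\le s\le t$, the class $Q-(P-s\beta_v)$ is nef on each component of $\beta_v$. The derivative of the volume is given by restricted volumes \cite{BFJ}, so
\[
\vol(P-t\beta_v)\ge P^n-nt\,Q^{n-1}\beta_v.
\]
By Galois symmetry, $Q^{n-1}\beta_v$ equals its average over $v$. This is at most $\epsilon\,Q^{n-1}\delta^{(1)}\le\epsilon(1+t)^{n-1}P^n$. Hence $P-t\beta_v$ is big when $1+t=(n\epsilon)^{-1/n}$. Letting $A\to0$ proves the lemma if this $t$ is at least $1$. Otherwise the lemma follows from $\beta\le N$.
\end{proof}

\subsection{Exploring dual graphs}
The \textit{weight} of a component of a stable curve is the degree on it of the log dualizing sheaf. Weights are positive integers, and are additive under degeneration. Fix $J\geq1$ and put $\epsilon_0=1/(3J(J+2)^3)$.

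Let $p$ be the point $x$ or a branch of a node. An \textit{exploration} from $p$ starts with the component containing $p$, and crosses nodes $e_1,e_2,\dots$, each leading from the explored part to a new component. Its \textit{cost} is $\sum_s\epsilon_0^{w_s}\ell_{e_s}$, where $w_s$ is the weight explored before crossing $e_s$. For $0\le j\le J$, let $T_j$ be the least cost of exploring weight greater than $j$, or $\infty$ if this is impossible. Contracting a node of length zero does not change $T_j$. So the local definitions glue to a divisor near the locus where $p$ is defined.

\begin{lemma}\label{explore}
If $p$ is defined along a curve $\Gamma$ and $T_j\neq\infty$, then $T_j\cdot\Gamma\le\psi_p\cdot\Gamma$.
\end{lemma}

\begin{proof}
We begin with a Hodge index estimate of a kind familiar in Arakelov theory (compare \cite{Zha}). Consider a generically smooth stable family over a complete curve, with a marked section $p$. In some fibres choose a proper connected subcurve $A_w\ni p$ of weight at most $J$. Let $\lambda_w$ be the least thickness of a node joining $A_w$ to its complement. We claim that
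\begin{equation}\label{hodge}
\sum_w\lambda_w\le3(J+2)^3\deg\psi_p.
\end{equation}
Let $\omega$ be the dualizing sheaf twisted by the sections other than $p$. If there is a reducible fibre, then $\omega$ is nef of fibre degree $h\ge1$. The class $u=p-\omega/h$ has fibre degree zero, and $u^2\ge-3\deg\psi_p$ because $\omega\cdot p=-p^2=\deg\psi_p$. The sheaf $\omega$ has degree at most $J$ on $A_w$ and at least $1$ on its complement, so $u\cdot A_w\ge1/(J+1)$. Also $A_w^2\ge-(J+2)/\lambda_w$. The Hodge index theorem gives
\[
\Big(u+\sum_w\frac{\lambda_wA_w}{(J+1)(J+2)}\Big)^2\le0,
\]
and \eqref{hodge} follows.

Now take an optimal exploration at the generic point of $\Gamma$, with cost $T'$. Suppose it enters the components $z_0,z_1,\dots$ through the branches $p_0=p,p_1,\dots$, and put $w_0=0$. The degree of $-\ell_e$ on $\Gamma$ is the sum of the degrees of the two cotangent classes at $e$. Therefore
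\[
T'\cdot\Gamma\le-\sum_{s\ge1}\epsilon_0^{w_s}\,\psi_{p_s}\cdot\Gamma.
\]
At a special point of $\Gamma$, follow the same exploration. On entering the degenerate curve $z_s$, explore it by always crossing its shortest available node, until it is exhausted or the total weight exceeds $j$. This takes at most $J$ steps, each with coefficient at most $\epsilon_0^{w_s+1}$. By \eqref{hodge}, applied to the normalization of $z_s$, these extra costs sum over all special points to at most $\epsilon_0^{w_s}\psi_{p_s}\cdot\Gamma$. Hence
\[
T_j\cdot\Gamma\le T'\cdot\Gamma+\sum_{s\ge0}\epsilon_0^{w_s}\,\psi_{p_s}\cdot\Gamma\le\psi_p\cdot\Gamma.\qedhere
\]
\end{proof}

\section{The ramification inequality}\label{sec:ineq}

For a cover of curves, (A1) gives $\deg R\ge\frac16\deg D$ at once. In higher dimension, a moving curve might meet $D$ almost only on unramified sheets. The following theorem rules this out.

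\begin{theorem}\label{ramification}
Consider a sequence of prepared covers $X\to\PP^1\times B$ of fixed dimension with admissible monodromy groups, and movable classes $\gamma$ on $X$. Then there is a constant $C$ such that, for all large $i$,
\[
D\cdot\gamma\le C\,(R+N'+M)\cdot\gamma.
\]
\end{theorem}

Suppose this fails. We may then assume that $D\cdot\gamma=1$ and $(R+N'+M)\cdot\gamma=o(1)$. Writing $a$ for the divisor $a_v$ of the fixed sheet, we have
\[
a\cdot\gamma=o(1),\qquad\bar a\cdot\gamma\ge1/3.
\]

\subsection{A polarization}
Call $r\in I$ \textit{$k$-wild} if $y_r\in\{0,1,\infty\}$ or if its inertia generator has $\fpr<1/k$. Call a cluster \textit{$k$-tame} if it has fewer than $k$ elements, none of them $k$-wild. The nef divisor
\[
m_k=\tfrac1kH^{(k)}+\max_{r\ k\text{-wild}}H_r
\]
dominates the sum of the $\delta_c$ over all clusters that are not $k$-tame. The ramified components of $D$ are bounded by $2R$, so Lemma \ref{sparse} gives
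\[
m_k\cdot\gamma\le1/k+4(n/k)^{1/n}+o(1).
\]
Choose $k_1<k_2<\cdots$ with $m_{k_l}\cdot\gamma\le4^{-l}$ for large $i$, and put
\[
P=N+A+\sum_{l\le l(i)}2^l\,m_{k_l}.
\]
Here $l(i)\to\infty$ slowly, and $A$ is the pullback of an ample class on $B$ with $A\cdot\gamma\le1$. Then $P$ is nef, big and Galois-invariant, and $P\cdot\gamma\le4$. Moreover $a_v\le P$, and $m_{k_l}\le2^{-l}P$ for each fixed $l$ and large $i$.

We rescale all $n$-fold intersection numbers so that $P^n=1$. Since $a\cdot\gamma=o(P\cdot\gamma)$, Siu's inequality gives $a^n=o(1)$. Let $\nu\le n-1$ be the largest integer for which $a^\nu P^{n-\nu}$ does not tend to zero. Put
\[
\gamma_v=a_v^\nu P^{n-\nu-1}.
\]
This is a movable class with $a_v\cdot\gamma_v=o(1)$. The heart of the proof is that many other sheets degenerate along the same class.

\begin{proposition}\label{key}
If $\nu\ge1$, then the sequence is quasirandom, and $a_{v'}\cdot\gamma_v=o(1)$ uniformly for $v'$ in a subset of $\Omega$ whose density is bounded away from zero.
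\end{proposition}

We prove this in Section \ref{sec:sheets}.

\begin{proof}[Proof of Theorem \ref{ramification}]
We first show that $\bar a\cdot\gamma_v=o(1)$. For $\nu=0$ this follows from Galois symmetry. Let $\nu\ge1$, and suppose that $\bar a\cdot\gamma_v\ge2c$ for a fixed $c>0$. Since $a_{v'}\cdot\gamma_v\le1$, the relation $a_{v'}\cdot\gamma_v\ge c$ on $\Omega^2$ has density at least $c$. By Proposition \ref{key}, for some $\eta\to0$ the relation $a_{v'}\cdot\gamma_v\le\eta$ also has density bounded away from zero.

Both relations are $G$-invariant, so their nontrivial singular values have multiplicity tending to infinity. As in \cite{Gow}, it follows that, for any subset of $\Omega$, the neighbourhood of almost every $v$ meets it in nearly the expected proportion. Iterating this, we find $v_s,v_s'$ for $1\le s\le3n$ such that the nef classes $b_s=a_{v'_s}$ satisfy
\[
b_s\cdot\gamma_{v_s}\ge c,\qquad b_t\cdot\gamma_{v_s}\le\eta\quad(t\ne s).
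\]
Put $b=\eta P+\sum b_s$. Some $s$ has $b_sb^{n-1}\le b^n/(3n)$, and then $b-2b_s$ is big. But its degree on $\gamma_{v_s}$ is at most $3n\eta-c<0$. This contradiction proves that $\bar a\cdot\gamma_v=o(1)$.

Now fix $0<\epsilon<1$. We have $(a+\epsilon P)^n\ge\epsilon^{n-\nu}a^\nu P^{n-\nu}$. In the expansion of $\bar a(a+\epsilon P)^{n-1}$, the terms with at least $\nu$ factors $a$ are $o(1)$, and the others sum to at most $2^n\epsilon^{n-\nu}$. By Siu's inequality, $C'(a+\epsilon P)-\bar a$ is big for large $i$, with $C'$ independent of $\epsilon$. Intersecting with $\gamma$ gives $1/3\le4C'\epsilon+o(1)$, which is false for small $\epsilon$.
\end{proof}

\subsection{Large discriminants}

\begin{proof}[Proof of Theorem \ref{large}]
Choose general coordinates on $\PP^n$, and put $y=x_1/x_0$ and $b=[x_0:x_2:\dots:x_n]$. We may blow up $X$ so that it is a prepared cover of $\PP^1\times\PP^{n-1}$. Let $\Jac\sim K_X+(n+1)L$ be the Jacobian divisor of $f$, and let $E\le\Jac$ be its $f$-exceptional part.

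Let $V$ be an exceptional prime divisor, and put $\lambda=1+\ord_V\Jac\le2\ord_VE$. A local vector field on $\PP^n$ lowers $\ord_V$ by at most $\lambda$. The vector fields in Lemma \ref{field} have at most a simple pole along $x_0=0$, and after clearing this pole they are tangent to all vertical hypersurfaces. Hence $N'\le L+2E$. Also $M\le L$.

The branch divisor has log canonical threshold at least $1/m$, so its order along $V$ is at most $m\lambda$. Hence $D\ge dL-2mE$. Along any admissible sequence, Theorem \ref{ramification} therefore gives a constant $C$ with
\begin{equation}\label{degree}
d\,L\cdot\gamma\le2m\,E\cdot\gamma+C\,(\Jac+L)\cdot\gamma
\end{equation}
for movable $\gamma$. The right side is at most $(C+2)m\,(K_X+(n+2)L)\cdot\gamma$. A sequence of counterexamples to the theorem, with constants tending to infinity, would contradict this by Proposition \ref{admissible}.
\end{proof}

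\section{Comparing the sheets of a cover}\label{sec:sheets}

In this section we prove Proposition \ref{key}. Fix $v$, and write $a=a_v$ and $\Pi=\Pi_v=a^{\nu-1}P^{n-\nu-1}$. For some fixed $c_0>0$ we have
\[
aP\Pi\ge c_0,\qquad a^2\Pi=o(1).
\]
So $a$ behaves like a fibre on a surface of class $\Pi$. For many $v'$ we will construct a part $\Sigma$ of this fibre, of self-intersection nearly zero, near which $a_{v'}=a_v$. The Hodge index theorem then makes $\Sigma$ nearly proportional to the whole fibre.

Write $a=\sum\alpha_FF$ with $F$ prime and $\alpha_F>0$. For a divisor $u$ defined near $F$, put $u(F)=\ord_F(u)/\alpha_F$. All lengths and levels at $F$ are measured in this way. The \textit{mass} of $F$ is $\mu(F)=\alpha_FFP\Pi$, so the total mass lies in $[c_0,1]$. For a cluster $c$ along $F$, the mass of the pair $(F,c)$ is $\delta_c(F)\mu(F)$.

\subsection{Good clusters}
Fix $k=k_l$ with $2^{-l}\le c_0/2$. Since $m_kP\Pi\le2^{-l}$, the pairs $(F,c)$ with $c$ active and $k$-tame have mass at least $c_0/2$. In particular some $g\ne1$ has $\fpr(g)\ge1/k$, so the sequence is quasirandom by (A3).

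For tame $c$ the group $G_c$ has bounded order, by (A2). Partition $\Omega$ into boundedly many \textit{classes} according to the stabilizer in $G_c$. Sheets in the same class give isomorphic pointed covers of the disc.

\begin{lemma}\label{good}
There are fixed $p,\eta,K>0$ such that, for each fixed $K_2$ and all large $i$, the pairs $(F,c)$ with the following properties have mass at least $c_0/8$:
\begin{enumerate}
\item $c$ is active and $k$-tame, and the class of $v$ has density at least $p$;
\item $\delta_c(F)\ge\eta$;
\item no value $H_{rr'}(F)$ with $r,r'\in c$ lies in $(K,K_2)$.
\end{enumerate}
\end{lemma}

We call these pairs \textit{good}.

\begin{proof}
Put $Q=N+2\sum_{s\le k}H^{(s)}$, which is nef and at most a bounded multiple of $P$. If $c$ is active and tame along $F$, then near $F$ the divisor $N-a$ is a sum of $\delta_{c'}$ with $|c'|<k$. By \eqref{compare} and \eqref{second}, $Q-a$ is nef on $F$. Hence $FP\Pi\le FQ^{\nu-1}P^{n-\nu}$.

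This bound does not depend on $v$, and its sum against the multiplicities of $N$ is bounded. So the average over $v$ of the mass of those active tame pairs for which the class of $v$ has density below $p$ is $O(p)$. By Galois symmetry the same holds for each $v$. Choose $p$ so that the pairs satisfying (1) have mass at least $c_0/4$.

Condition (2) removes mass at most $k\eta$. For (3), each pair has fewer than $k^2$ values $H_{rr'}(F)$, so the masses removed by disjoint intervals sum to at most $k^2$. Thus for some $K\geq1$ the limiting mass removed by $(K,K_2)$ is below $c_0/32$ for all $K_2$.
\end{proof}

For a good pair, the component over the disc of $c$ that contains $x$ defines a subcurve $\mathcal K$ of $\mathcal C_v$ along $F$. Fix $J$ bounding its weight and its degree over the disc. Every node leaving $\mathcal K$ points outward and has length at least $\eta/J$.

\subsection{Energy}
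Form a graph whose vertices are the $F$ and whose edges are the components $\Lambda$ of the intersections $F\cap F'$. Give an edge the conductance $c_\Lambda=\alpha_F\alpha_{F'}\Lambda\Pi\ge0$. For a function $\theta$ on the vertices, put
\[
\mathcal E(\theta)=\sum_\Lambda c_\Lambda\big(\theta(F)-\theta(F')\big)^2,\qquad
\mathcal L\theta(F)=\sum_{\Lambda\subset F}c_\Lambda\big(\theta(F')-\theta(F)\big).
\]
Let $u$ be effective near $F$, and let $u^\circ$ be the part of $u$ whose components do not lie in $a$. Expanding $uF$ gives
\begin{equation}\label{laplace}
\mathcal Lu(F)=\alpha_F\,uF\Pi-\alpha_F\,u^\circ F\Pi-u(F)\,\alpha_F\,aF\Pi.
\end{equation}
If $u$ is nef and effective on $W$, the three terms are nonnegative, and each sums over $F$ to at most $ua\Pi$. So for two such divisors, and a monotone $\lambda$-Lipschitz function $\varphi$ with values in $[0,1]$, summation by parts gives
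\begin{equation}\label{bounded}
\mathcal E\big(\varphi\circ(u_1-u_2)\big)\le3\lambda\,(u_1+u_2)a\Pi.
\end{equation}

We also need multivalued functions. A \textit{system} consists of boundedly many objects $\tau$ over each vertex, numbers $0<\chi(\tau)\le1$, and, for each edge, a partial bijection \textit{linking} the objects over its two ends. Its energy $\mathcal E(\chi)$ is the sum of $c_\Lambda(\chi(\tau)-\chi(\tau'))^2$ over linked pairs and of $c_\Lambda\chi(\tau)^2$ over objects unlinked along $\Lambda$. The next lemma is a discrete form of the logarithmic Caccioppoli inequality.

\begin{lemma}\label{log}
Suppose each object $\tau$ over $F$ carries a divisor $u\ge a$ defined near $F$, with $u\cdot\Gamma\le2a\cdot\Gamma$ for all curves $\Gamma\subset F$. Suppose linked objects carry the same divisor along their edge. Then
\[
\sum_{\mathrm{linked}}c_\Lambda\min\big(\chi(\tau),\chi(\tau')\big)^2\log^2\frac{u(F)}{u(F')}\le4\mathcal E(\chi)+o(1).
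\]
\end{lemma}

\begin{proof}
By \eqref{laplace} we have $\mathcal Lu(F)\le2\alpha_FaF\Pi$. Multiply by $\chi^2/u(F)\le1$ and sum over all objects. The right side becomes $O(a^2\Pi)=o(1)$. On the left, sum by parts, putting $\chi'=0$ across unlinked edges, and use the identity
\[
(u-u')\Big(\frac{\chi^2}u-\frac{\chi'^2}{u'}\Big)=(\chi-\chi')^2-uu'\Big(\frac\chi u-\frac{\chi'}{u'}\Big)^2.
\]
This gives $\sum c_\Lambda uu'(\chi/u-\chi'/u')^2\le\mathcal E(\chi)+o(1)$. Finally,
\[
\min(\chi,\chi')\,|\log(u/u')|\le\sqrt{uu'}\,|\chi/u-\chi'/u'|+|\chi-\chi'|.\qedhere
\]
\end{proof}

\subsection{Subcurves of one sheet}
Take a small fixed $t>0$, and put $t_j=t\,(\epsilon_0^J/8)^{J-j}$ for $0\le j\le J$. Consider explorations from a branch $p$, and suppose that for some $j\geq1$
\begin{equation}\label{gap}
T_{j-1}(F)<2t_{j-1},\qquad T_j(F)>t_j/2.
\end{equation}
An optimal exploration for $T_{j-1}$ then reaches weight exactly $j$. It crosses only nodes shorter than $t_j/4$, and every node leaving the explored subcurve is longer than $t_j/4$. So this subcurve is uniquely determined, and we call it the \textit{$j$-th piece at $p$}. If \eqref{gap} holds at both ends of an edge, then it holds for all interpolated lengths. Hence the two pieces have the same specialization to the edge.

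Define objects $\tau=(j_0,e_1,j_1,\dots,e_s,j_s)$ over $F$ recursively, together with subcurves $S(\tau)$. Start with the $j_0$-th piece at $x$. At each step choose an inward boundary node $e$ of the current subcurve with $\ell_e(F)<2K$, and add a piece at the far branch of $e$. We keep only those objects for which $S(\tau)$ has weight at most $J$, and its marked points and boundary nodes have index at most $J$.

Let $\chi(\tau)$ be a product of Lipschitz cutoffs, one for each piece and each chosen node. The cutoff of a piece vanishes unless \eqref{gap} holds, and equals $1$ if $T_{j-1}\le t_{j-1}$ and $T_j\ge t_j$. The cutoff of a node vanishes for $\ell_e\ge2K$, and equals $1$ for $\ell_e\le K$. Two objects are linked if they have the same specialization to the edge.

\begin{lemma}\label{system}
This system has $\mathcal E(\chi)=o(1)$.
\end{lemma}

\begin{proof}
We induct on the number of pieces, which is at most $J$. Attach to an object and an inward boundary node $e$ the divisors
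\[
u_j=a+\ell_e+\min(T_j,a),\qquad0\le j\le J,
\]
where $T_j$ is taken at the far branch $p$ of $e$. We have $\ell_e\cdot\Gamma\le-\psi_p\cdot\Gamma$, so Lemma \ref{explore} and \eqref{compare} give $u_j\cdot\Gamma\le2a\cdot\Gamma$. The new cutoffs are fixed Lipschitz functions of the numbers $\log u_j(F)$. So Lemma \ref{log} bounds the new energy by a constant times the old energy, plus $o(1)$. For the first piece, start from the constant function $1$, omit $\ell_e$, and use $\psi_x\cdot\Gamma\le a\cdot\Gamma$ from \eqref{psi}.
\end{proof}

We record two bounds on levels. Counting the zeros and poles of $dy$ on the part of $S(\tau)$ over a disc shows that interior nodes have index at most $(J+2)^2$. The component of $x$ has level $1$. Every other component is reached from it through at most $J$ nodes, each either shorter than $t$, or inward and shorter than $2K$. So, for $t$ small enough and a fixed $K_1$:
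\begin{equation}\label{levels}
\begin{gathered}
\text{the components of $S(\tau)$ have level less than $K_1$, and}\\
\text{$H_r(F)\ge1/2$ whenever $y_r$ lies beyond an inward boundary node of $S(\tau)$.}
\end{gathered}
\end{equation}

\subsection{Matching two sheets}
Let $v'$ be another sheet, with its own graph and its own system $\chi'$. In a nearby smooth fibre, the subcurve $S(\tau)$ corresponds to a subsurface containing $x$. It is bounded by one vanishing circle from each boundary chain of the admissible cover. We say that objects $\tau,\tau'$ over the same $F$ \textit{match} if these circles can be chosen so that the two pointed subsurfaces are isomorphic over $\PP^1$.

\begin{lemma}\label{equal}
If two objects match over $F$, then $a_v=a_{v'}$ in a neighbourhood of $F$.
\end{lemma}

\begin{proof}
The isomorphism persists at every point $w\in F$. Suppose a cluster at $w$ is inactive for $v'$. Then its disc lifts to a disc containing $x$ and no other marked point. Each boundary circle is essential, and can be taken disjoint from the circle of the cluster, so it lies outside this lifted disc. Hence the lifted disc lies in the common subsurface, and the cluster is inactive for $v$ too. The argument is symmetric.
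\end{proof}

For a matching pair, corresponding boundary chains begin at the same component, and the isomorphism extends for as long as they lie over the same path in the target tree. For outward chains this holds until the shorter one ends. For an inward node $e$, let $h_e$ be the level at which one chain ends or the two diverge. It equals $H_{rr'}$ for two indices $r,r'$ beyond $e$.

Choose $k'=k_{l'}$ large, and then $K_2>K_1$ large. Let $[s]$ denote the number $s$ truncated to $[0,1]$, and put
\[
\zeta_0(F)=[\,2-8m_{k'}(F)\,],\qquad
\zeta(h)=\left[\frac{\log(1+h)-\log(1+K_1)}{\log(1+K_2)-\log(1+K_1)}\right].
\]
Define $\sigma(F)=0$ if no objects match over $F$, and otherwise
\[
\sigma(F)=\max_{\tau,\tau'\text{ matching}}\ \min\Big(\chi(\tau),\ \chi'(\tau'),\ \zeta_0(F),\ \min_{e\text{ inward}}\zeta(h_e(F))\Big).
\]

\begin{lemma}\label{sigma}
Let $\epsilon>0$. For suitable fixed $k',K_2$ and all large $i$, we have $\mathcal E(\sigma)\le\epsilon$ for every $v'$, and $\sum_F\sigma(F)\mu(F)\ge pc_0/32$ for a proportion at least $pc_0/32$ of the $v'$.
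\end{lemma}

\begin{proof}
By \eqref{bounded} we have $\mathcal E(\zeta_0)\le24\cdot2^{-l'}$. For $r\ne r'$ put
\[
\omega_{rr'}(F)=\big[\,4\min(H_r,H_{r'})(F)-4m_{k'}(F)\,\big].
\]
Where this is positive, $y_r$ and $y_{r'}$ are among the $k'$ values nearest to $y$. Along the adjacent edges, $\min(H_r,H_{r'})$ is therefore one of the divisors $H^{(s)}-H^{(s-1)}$ with $s\le k'$. So \eqref{bounded} gives $\sum_{r,r'}\mathcal E(\omega_{rr'})\le C(k')$.

On such an $F$ we have $y_r=y_{r'}=y$, so $H_{rr'}\cdot\Gamma=2M\cdot\Gamma\le a\cdot\Gamma$ for curves $\Gamma\subset F$. Lemma \ref{log}, applied to $u=a+H_{rr'}$, now gives
\begin{equation}\label{deep}
\sum_{r,r'}\sum_\Lambda c_\Lambda\big(\zeta(H_{rr'}(F))-\zeta(H_{rr'}(F'))\big)^2\le\frac{4C(k')+o(1)}{\log^2\big((1+K_2)/(1+K_1)\big)},
\end{equation}
where the inner sum is over the edges with $\omega_{rr'}=1$ at both ends.

Consider an edge with $\sigma(F)>\sigma(F')$, and let $\tau,\tau'$ realize $\sigma(F)$. By Lemma \ref{equal}, the multiplicities $\alpha_F,\alpha_{F'}$ and the conductance of the edge are the same for $v$ and $v'$. If $\tau$ or $\tau'$ is unlinked, or if $\zeta_0(F')=0$, then $\sigma(F)$ is at most the variation of $\chi$, $\chi'$ or $\zeta_0$ along the edge.

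Otherwise, write each $h_e$ as $H_{rr'}$ along the edge. By \eqref{levels} we have $\omega_{rr'}=1$ at both ends. If some $\zeta(h_e(F'))$ vanishes, then $\sigma(F)$ is at most a variation occurring in \eqref{deep}. If none vanishes, then by \eqref{levels} the common part of each pair of inward chains has positive length at $F'$. The same holds for the outward chains, since both persist at $F'$. Moving the boundary circles into these common parts shows that the linked objects match over $F'$.

In every case, $\sigma(F)-\sigma(F')$ is at most one of these variations. So $\mathcal E(\sigma)$ is at most the sum of $\mathcal E(\chi)$, $\mathcal E(\chi')$, $\mathcal E(\zeta_0)$ and \eqref{deep}. By Lemma \ref{system} this proves the first claim.

For the second claim, let $(F,c)$ be good and let $v'$ be in the class of $v$. Then $\mathcal K$ is the same for both sheets. Take $t\le\epsilon_0^J\eta/J$. An exploration starting in $\mathcal K$ must leave it to exceed weight $J$, so $T_J\ge t_J$. For the least $j$ with $T_j\ge t_j$, the $j$-th piece has cutoff $1$, lies in $\mathcal K$, and is the same for $v$ and $v'$.

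Add such pieces until no inward boundary node has length at most $K$. This gives matching objects with $\chi=\chi'=1$. Each $h_e(F)$ exceeds $K$, and hence is at least $K_2$ because the pair is good. Thus $\sigma(F)=\zeta_0(F)$.

The vertices with $\zeta_0<1$ have mass at most $8\cdot2^{-l'}$, which we may assume is below $c_0/16$. By Lemma \ref{good}, the average over $v'$ of $\sum\sigma\mu$ is at least $pc_0/16$. Since this sum is at most $1$, the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Take $v'$ as in the second claim of Lemma \ref{sigma}, and put $\Sigma=\sum\sigma(F)\alpha_FF\le a$. By \eqref{laplace} we have $\Sigma^2\Pi\ge-\mathcal E(\sigma)\ge-\epsilon$. By Lemma \ref{equal} we have $a_{v'}\Sigma\Pi=a\Sigma\Pi=o(1)$.

Let $\lambda=\Sigma P\Pi/aP\Pi$, which lies in $[pc_0/32,1]$, and put $u=\Sigma-\lambda a$. Then $uP\Pi=0$ and $u^2\Pi\ge-\epsilon-o(1)$. The class $a_{v'}$ is nef and at most $P$, so the Hodge index theorem gives
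\[
(u\,a_{v'}\Pi)^2\le(-u^2\Pi)(P^2\Pi)\le\epsilon+o(1).
\]
Therefore $\lambda\,a_{v'}\cdot\gamma_v\le\sqrt\epsilon+o(1)$. Since $p$ and $c_0$ do not depend on $\epsilon$, we conclude by letting $\epsilon\to0$ slowly.
\end{proof}

\section{Covers with bounded discriminant}\label{sec:bounded}

In this section we prove Theorem \ref{main}. A sequence of counterexamples has branch divisors of bounded degree, and so has a limiting orbifold structure. We show that either (d) holds, or this orbifold has covers on which Theorem \ref{ramification} is violated.

\subsection{The limiting orbifold}
Suppose that the $i$-th cover satisfies none of (a)--(d) with $C=i$. We may assume that the sequence is admissible.

Pass to a prepared resolution, with reduced exceptional divisor $E$. The class $K-L/i+tE$ is not big for any $t$, so it is nonpositive on some movable class of $L$-degree one. Letting $t\to\infty$ gives a movable $\gamma$ with
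\[
L\cdot\gamma=1,\qquad E\cdot\gamma=0,\qquad\Jac\cdot\gamma\le n+1+o(1).
\]
The pullback of $\gamma$ to any further cover also vanishes on all divisors exceptional over $\PP^n$.

By \eqref{degree}, the branch divisors $\cD=\sum\cD_s$ have bounded degree. We may assume that they lie in one irreducible family with a simultaneous log resolution, and that they leave every proper closed subfamily. We identify the groups $\pi_1(\PP^n\smallsetminus\cD)$ with one group $\pi$, having meridians $g_s$ and monodromy maps $\rho_i\colon\pi\to G$. A construction made for a very general member of the family spreads out, with bounded degrees, to all large $i$.

Assume that $\fpr(\rho_i(g))$ converges for every $g\in\pi$. Let $\pi_0$ be the normal subgroup generated by the elements with positive limit. By (A2), each finitely generated subgroup of $\pi_0$ has bounded image in $G$. Let $e_s\le\infty$ be the order of $g_s$ in $\pi/\pi_0$, and put
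\[
\Delta=\sum_s(1-1/e_s)\,\cD_s.
\]
Let $\cD^*$ be the sum of those $\cD_s$ for which $e_s<\infty$ and $\rho_i(g_s^{e_s})\ne1$.

\begin{lemma}\label{limit}
We have $\deg\Delta\le n+1$, and $(\PP^n,\Delta+c\,\cD^*)$ is log canonical for some $c>0$. If $\deg\Delta=n+1$ and $e_s<\infty$, then the components of $f^*\cD_s$ whose ramification index is not $e_s$ have total $\gamma$-degree $o(1)$.
\end{lemma}

\begin{proof}
If $l$ is fixed and not divisible by $e_s$, then $\fpr(\rho_i(g_s^l))\to0$. By Lemma \ref{sparse}, the components of $f^*\cD_s$ of index $l$ have $\gamma$-degree $o(1)$. When $e_s<\infty$, only boundedly many indices occur. Hence $\Jac\cdot\gamma\ge\deg\Delta-o(1)$, and the components of index at least $2e_s$ contribute a further fixed multiple of their degree. This gives the first and last claims.

Let $(X,\Theta)$ be log canonical, where $X$ is now the finite cover, with ramification divisor $R_f$. The divisor $R_f+\Theta$ is $\mathbb Q$-Cartier. Fix a divisor over $\PP^n$ of log discrepancy $\lambda$. Along any divisor above it with ramification index $e$, the order of $R_f+\Theta$ is at most $e\lambda$. Taking norms shows that $(\PP^n,f_*R_f/\deg f)$ is log canonical.

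The coefficient of $\cD_s$ in this pair is $1-(\text{number of cycles of }\rho_i(g_s))/|\Omega|$. In the limit it is at least $1-1/e_s$. By (A1) it exceeds this by at least $1/(6e_s)$ when $\cD_s\subset\cD^*$.
\end{proof}

We now use the following theorem of Fu and Song \cite[Theorem 1.3]{FS}. If $(Y,\Delta)$ is a projective log canonical pair with coefficients $1-1/e_s$, where $e_s\le\infty$, and $-(K_Y+\Delta)$ is nef, then the quotient of $\pi_1(Y_{\rm reg}\smallsetminus\Delta)$ by the relations $g_s^{e_s}=1$ is virtually nilpotent.

So $\pi^{\rm orb}=\pi/\langle\!\langle g_s^{e_s}\rangle\!\rangle$ has a torsion-free nilpotent normal subgroup $\pi'$ of finite index. Suppose $\cD^*=0$. Then $\rho_i$ factors through $\pi^{\rm orb}$, and $G$ has a nilpotent normal subgroup of bounded index. By primitivity this is a regular elementary abelian subgroup. Moreover the inertia group along $\cD_s$ has order at most $e_s$, so $-K_Z$ is nef. Thus (d) holds, contrary to assumption.

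From now on $\cD^*\ne0$. Then $\rho_i(\pi_0)\neq1$, so the sequence is quasirandom and Remark \ref{subgroups} applies.

\subsection{Foliations}
We need a lemma on foliations. Part (1) concerns the log leaves of Araujo and Druel \cite{AD}, and part (2) is a form of Bogomolov--Sommese vanishing.

\begin{lemma}\label{leaf}
Let $\cF$ be an algebraically integrable foliation on $\PP^n$ with $0<\operatorname{rank}\cF<n$, and let $V$ be the normalized closure of a general leaf.
\begin{enumerate}
\item We have $K_\cF|_V=K_V+E_V$, where $E_V$ is effective, integral, and contains every prime divisor mapping into $\Sing\cF$.
\item If $\Theta$ is $\cF$-invariant and $(\PP^n,\Theta)$ is log canonical, then $\deg\Theta\le n+1+\deg K_\cF$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cutting by general hyperplanes reduces both claims to rank one. Let $\xi$ generate $\cF$ near a point $o$. On a branch of a general leaf at $o$, write $\xi=t^{l+1}\partial_t$ up to a unit. The coefficient of $E_V$ there is $l+1$, which is zero if $\xi(o)\neq0$. If $\xi(o)=0$, applying $\xi$ to a coordinate of least order on the branch gives $l\ge0$. This proves (1).

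Let $\sigma=db_1\wedge\dots\wedge db_{n-1}$, where the $b_j$ are independent first integrals. Regard it as a rational section of $\det N_\cF^*$. Its divisor is invariant, of degree $-n-1-\deg K_\cF$. Suppose the branch meets $\operatorname{div}\sigma+\Theta$ at $o$. Then $\xi(o)=0$. As the leaf varies, the branches define a divisor over $\PP^n$, of log discrepancy $\lambda$, say. The local generator $\iota_\xi(dx_1\wedge\dots\wedge dx_n)$ equals $t^{\lambda+l}\sigma$ up to a unit, and $\Theta$ has order at most $\lambda$. So the local intersection number is at most $-l\le0$. Hence $\deg(\operatorname{div}\sigma+\Theta)\le0$, which is (2).
\end{proof}

Put $\kappa(\cF)=\deg(K_\cF+\Delta^h)$, where $\Delta^h$ is the non-invariant part of $\Delta$. Thus $\kappa(0)=0$ and $\kappa(T_{\PP^n})\le0$. Applying Lemma \ref{leaf}(2) to $\Delta-\Delta^h+c\,\cD^*$ gives, for algebraically integrable $\cF$:
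\begin{equation}\label{star}
\text{if $\cF\ne0$ and $\kappa(\cF)\le\kappa(T_{\PP^n})$, then $\cD^*$ is not $\cF$-invariant.}
\end{equation}

Let $Y\to\PP^n$ be the finite Galois cover given by $\pi'$. It is ramified to order exactly $e_s$ over $\cD_s$ when $e_s<\infty$. Let $\partial Y$ be the reduced preimage of $\lfloor\Delta\rfloor$, and let $U$ be the preimage of $\PP^n\smallsetminus(\lfloor\Delta\rfloor\cup\Sing\cD)$. Then $U$ is smooth and $\pi_1(U)=\pi'$.

\begin{lemma}\label{tower}
We have $\deg\Delta=n+1$. There is an algebraically integrable foliation $\cF\ne0$ with $\kappa(\cF)=0$ whose general leaf $U_b$ in $U$ is birational to its quasi-Albanese variety.
\end{lemma}

\begin{proof}
Put $\cF_0=T_{\PP^n}$. Let $\cF_{j+1}\subset\cF_j$ be the common kernel of the logarithmic $1$-forms on the general leaves of $\cF_j$ in $U$. It is Galois-invariant, so it descends to $\PP^n$.

We claim that $\kappa(\cF_{j+1})\le\kappa(\cF_j)$. Let $\Gamma\subset Y$ be the preimage of a general line, and consider the family of leaves of $\cF_j$ through the points of $\Gamma$. Pass to a finite cover of $\Gamma$ so that the local monodromy is unipotent. Let $\mathbb E$ be the canonical extension of the bundle of logarithmic $1$-forms on these leaves \cite{SZ}. It is an extension of a flat bundle with finite monodromy, given by residues, by the Hodge bundle of a family of abelian varieties. So it is nef \cite[Theorem 5]{Kaw}.

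The foliation is regular along $\Gamma$, so the family of leaves is smooth along its tautological section. Evaluation therefore gives a map
\[
\mathbb E\to\big(\cF_j\cap T_Y(-\log\partial Y)\big)^*\big|_\Gamma.
\]
Its image has full rank in the annihilator of $\cF_{j+1}$. The degree of that annihilator is a positive multiple of $\kappa(\cF_j)-\kappa(\cF_{j+1})$, and the claim follows.

Suppose the sequence stabilizes at $\cF_j\ne0$. Its leaves in $U$ have first Betti number zero, so their fundamental groups map trivially to $\pi'$. The monodromy group of a general leaf in $\PP^n\smallsetminus\cD$ is then a normal subgroup of $G$ of bounded order, and hence is trivial. So $\cD$ is invariant, contradicting \eqref{star}.

The sequence therefore reaches $0$, and all $\kappa(\cF_j)$ vanish. In particular $\deg\Delta=n+1$. Let $\cF$ be the last nonzero term, and let $\overline U_b$ be the normalized closure of $U_b$ in $Y$. By Lemma \ref{leaf}(1) and Riemann--Hurwitz,
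\begin{equation}\label{cy}
K_{\overline U_b}+E_b\sim_{\mathbb Q}0,
\end{equation}
where $E_b\ge0$ has coefficient at least one along each divisor outside $U_b$. The quasi-Albanese map of $U_b$ is generically finite, so $U_b$ has logarithmic Kodaira dimension zero. By \cite[Theorem 28]{Kaw}, the quasi-Albanese map of such a variety is dominant with irreducible general fibre. So here it is birational.
\end{proof}

\subsection{Division covers}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\cF$ as in Lemma \ref{tower}. There are two cases.

\emph{The quasi-Albanese variety of $U_b$ is abelian.} Then $K_{\overline U_b}$ is effective, so $E_b=0$ in \eqref{cy}. If $\cF\ne T_{\PP^n}$, an invariant hypersurface would cut the closure of a general leaf in a divisor inside $\Sing\cF$, forcing $E_b\neq0$. Hence $\cF=T_{\PP^n}$, $\partial Y=0$, and $Y$ is birational to an abelian variety $A$.

The invariant volume form has no zeros on $Y$, and every divisor on $A$ has a multiple that moves. So the birational map is an isomorphism in codimension one. Big divisors on $A$ are ample, and therefore $Y=A$.

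For a suitable origin and $m\equiv1\pmod{\deg(Y/\PP^n)}$, multiplication by $m$ commutes with the Galois group. It descends to a map $\varphi\colon\PP^n\to\PP^n$ with $\varphi^*\mathcal O(1)=\mathcal O(m^2)$. This map is branched only over the $\cD_s$, with indices dividing $e_s$. Let $f'\colon X'\to\PP^n$ be the normalized pullback of $f$ by $\varphi$, with hyperplane class $L'$.

The branch divisor of $f'$ contains $\varphi^{-1}(\cD^*)$, so its degree is at least a fixed multiple of $m^2$. By the last claim of Lemma \ref{limit}, the ramification divisor of $X'\to X$ has $\gamma$-degree $o(1)$. So $K_{X'}\cdot\gamma\le o(1)$, while $L'\cdot\gamma=m^{-2}$. Let $m\to\infty$ slowly. The covers $f'$ are admissible by Remark \ref{subgroups}, and they violate \eqref{degree}.

\emph{The quasi-Albanese variety of $U_b$ contains a nontrivial torus.} The evaluation map in the proof of Lemma \ref{tower} is now an injection of a nef bundle into a bundle of the same rank and of degree zero. So it is an isomorphism.

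The foliation by orbits of the maximal torus is dual to the flat quotient of $\mathbb E$, so it has $\kappa=0$. By \eqref{star}, the orbits of some primitive cocharacter are transverse to a component of the preimage of $\cD^*$. This cocharacter is defined after a finite cover of the space of leaves. Let $Y_2\to Y$ be the resulting finite cover, which is ramified only along $\cF$-invariant divisors. Then $Y_2$ is birational to $\mathbb G_m\times B$, with coordinate $y_2$ on the first factor.

The vector field $\xi=y_2\,\partial/\partial y_2$ is a residue functional on $\mathbb E$. We can choose $\Gamma$ through a general point of any given divisor. So $\xi$ is regular in codimension one on $Y_2$, and it is tangent to the preimage of $\partial Y$ and to all vertical divisors.

Put $y_2=y^m$, and pull $f$ back to $\PP^1\times B$ with coordinate $y$. Let $m\to\infty$ slowly, so that the new sequence is admissible. We estimate the four terms of Theorem \ref{ramification}, ignoring divisors exceptional over $\PP^n$.
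\begin{itemize}
\item $M\cdot\gamma=O(1/m)$.
\item $N'\cdot\gamma\le2M\cdot\gamma$ by Lemma \ref{field}, because $y\,\partial/\partial y=m\xi$ does not lower the order along a vertical divisor.
\item $R\cdot\gamma=o(1)$. The part of $R$ over $y=0,\infty$ is at most $2M$. The rest lies over components of $f^*\cD_s$ with $e_s<\infty$ and index other than $e_s$, so Lemma \ref{limit} applies.
\item $D\cdot\gamma$ is bounded away from zero, because $D$ contains the full preimage of the transverse component over $\cD^*$.
\end{itemize}
This contradicts Theorem \ref{ramification}.
\end{proof}

\begin{remark}
Some hypothesis on singularities is needed in Theorem \ref{main}. Take a cover of $\PP^1$ with three branch points, and pull it back along a pencil of hyperplanes in $\PP^n$ with $n\ge2$. The normalization has $\vol(K_X)=0$, and every primitive group with two generators occurs in this way.
\end{remark}

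We have not treated arbitrary rational maps, beyond Theorem \ref{large}. New examples appear there: multiplication by $p$ on a general rational elliptic surface has monodromy group $\FF_p^2\rtimes\mathrm{SL}_2(\FF_p)$. This leads to the following problem.

\begin{problem}
Consider an indecomposable rational map of large degree between rationally connected $n$-folds, not of alternating type. Is it always pulled back from a finite quotient of an isogeny between families of semiabelian varieties?
\end{problem}

\end{document}
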